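\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\def\PGL{\mathrm{PGL}}\def\GL{\mathrm{GL}}\def\SO{\mathrm{SO}}\def\sst{\mathrm{ss}}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cI{\mathcal I}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cS{\mathcal S}\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\bC{\mathbb C}\def\bG{\mathbb G}\def\bH{\mathbb H}\def\bL{\mathbb L}
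\def\bQ{\mathbb Q}\def\bT{\mathbb T}\def\bZ{\mathbb Z}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fl{\mathfrak l}\def\fm{\mathfrak m}
\def\fp{\mathfrak p}\def\ft{\mathfrak t}\def\fu{\mathfrak u}\def\fz{\mathfrak z}

\begin{document}
\title[The $y$-genus for $G$-Higgs bundles]{The $y$-genus of the moduli stack of $G$-Higgs bundles on a curve (for every semisimple group and every degree)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garc\'ia-Prada and Heinloth proved Hausel's formula for the $y$-genus of the space of $\PGL_n$-Higgs bundles of degree coprime to $n$. We determine the $y$-genus of the stack of semistable $G$-Higgs bundles, which is singular in general, for every semisimple group $G$ and every degree. The answer is a finite sum of constant terms of explicit algebraic functions attached to the root datum. For $\SO_5$ we obtain a closed formula, which involves $\sqrt{5+6y+5y^2}$.
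\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g\geq2$, let $G$ be a connected semisimple group, and let $\cM^{d,\sst}(G)$ be the stack of semistable $G$-Higgs bundles of degree $d\in\pi_1(G)$. We study its compactly supported $y$-genus
$$H_y(\cX):=\sum_{k,p}(-1)^k\dim\gr_F^pH^k_c(\cX)\,y^p\in\bZ((y^{-1})).$$
For $(n,d)=1$, Garc\'ia-Prada and Heinloth \cite{GH} proved Hausel's conjecture \cite{Ha} that
\begin{equation}\label{hausel}
H_y(\cM^{d,\sst}(\PGL_n))=y^{(g-1)(n^2-1)}\sum_{m|n}\frac{\mu(m)}m\Big(m\,\frac{1-y^n}{1-y}\prod_{j=1}^{n/m-1}(1-y^{jm})^2\Big)^{g-1}.
\end{equation}

For $\GL_n$ the whole $E$-series is now known in every degree \cite{Sch,MS,FSS,Me}. Those computations rest on the combinatorics of partitions. For general $G$, Jakob and Yun \cite{JY} relate point counts of parabolic Higgs bundles to indecomposable bundles, Seroux \cite{Se} counts components of the semistable nilpotent cone, and Liu and Schaffhauser \cite{LS} compute Hodge numbers for bundles without Higgs field. We know of no earlier computation of $H_y(\cM^{d,\sst}(G))$ outside type $A$, where there is no analogue of a coprime degree.

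Here we remove both hypotheses of \eqref{hausel}, the one on the group and the one on the degree.

The statement needs some notation. Let $\sigma$ be an automorphism of $G$ preserving a pinning with maximal torus $T$; the reader may first take $\sigma=1$. Let $\Sigma$ be the set of $\sigma$-orbits of simple roots, and put $\gamma_i:=\sum_{\alpha\in i}\alpha^\vee$ for $i\in\Sigma$. Write $\fg_{\gamma=j}$ for the $j$-eigenspace of $\gamma\in\ft$. For $z\in\exp(\ft^\sigma)\sigma$ and variables $t,v$ put
\begin{gather*}
b^\gamma:=\prod_{j\neq0}\det\Big(\frac{(1-vz)(1-tz)}{(1-z)(1-tvz)}\,\Big|\,\fg_{\gamma=j}\Big)^{j},\qquad
Q_{ij}:=-\frac1{|j|}\,\partial_{\gamma_j}\log b^{\gamma_i},\\
R:=\frac{\det(1-tvz\,|\,\fg)}{\det(1-tz\,|\,\fg)},\qquad
\Theta:=Q\,R\,\frac{\det(1-vz\,|\,\fg)}{\det(1-z\,|\,\fg/\ft)}.
\end{gather*}
Here $Q_I:=\det(Q_{ij})_{i,j\in I}$ for $I\subset\Sigma$, and $Q:=Q_\Sigma$.

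Let $M_I$ be the standard Levi subgroup given by $I$, and let $\ft_I$ be the span of the $\gamma_i$, $i\in I$. Let $\fa_I$ be the $\sigma$-fixed part of the centre of $\fm_I$, and $\gamma\mapsto\bar\gamma$ the orthogonal projection $\ft\to\fa_I$. Let $m_I$ be the index of the projection of the coroot lattice in the projection of $X_*(T)$.

For $u\in\exp\fa_I$ put $x_i:=\alpha(u)^{-1}$, where $\alpha\in i\notin I$. We expand all functions in the range $|v|\ll|x_i|\ll|t|\ll1$, that is, in $t$, $x_i/t$ and $v/\prod x_i^n$ with $n\gg0$. Then $b^{\bar\gamma}$ is a power of $t$ times a series with constant term $1$. The equations $b^{\gamma_i}=1$ ($i\in I$) have a series solution $z_I\in u\exp(\ft_I)\sigma$ on which $\det(1-z|\fm_I/\ft)$ has nonzero constant term. Any such solution may be used below (Proposition \ref{index}).

Finally, write $d\in\pi_1(G)^\sigma$ as $\sum d_i\gamma_i$ with $0<d_i\leq1$, let $\Phi^+$ be the set of positive roots, and define
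\begin{align*}
\langle f\rangle_d&:=\sum_{I\subset\Sigma}\frac{(-1)^{|\Sigma-I|}}{m_I^{2g}}\,
\CT_x\Big[f\,\Theta^{g-1}\frac Q{Q_I}\prod_{i\notin I}\frac{b^{d_i\bar\gamma_i}}{1-b^{\bar\gamma_i}}\Big]_{z=z_I},\\
Z(G,\sigma,d)&:=y^{(g-1)\dim G}\,\CT_t\Big\langle1-\prod_{j=0}^{|\Phi^+|}(1-v^{-2j}R^2)\Big\rangle_d\Big|_{v=1/y},
\end{align*}
where $\CT$ denotes the constant term. For the trivial group $Z=1$.

\begin{theorem}\label{main}
For every connected semisimple group $G$ and every $d\in\pi_1(G)$,
$$\frac{H_y(\cM^{d,\sst}(G))}{y^{(g-1)\dim G}}=\sum_L\frac1{|W(L)|}\sum_{w\in W(L)}P_w(y)\det(1-w)^g\det(1-yw)^{g-1}Z(\bar L,w,d).$$
Here $L$ runs over the conjugacy classes of Levi subgroups with $d\in\pi_1([L,L])$, and $\bar L$ is the quotient of $L$ by its connected centre. The group $W(L)=N_G(L)/L$ acts on $\bar L$ by pinned automorphisms, and the determinants are taken on the centre $\fz_L$ of $\fl$. The polynomial $P_w(y)=\sum_X\mu(X)y^{\dim X}$ is the characteristic polynomial of the poset of $w$-stable intersections of root hyperplanes in $\fz_L$.
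\end{theorem}

In the situation of \eqref{hausel} only $L=G$ occurs. On the way we also compute the $y$-genus for Higgs fields with values in any line bundle of degree $>2g-2$ (Proposition \ref{twisted}).

For $\SO_5$ the answer can be written out completely. Abbreviate $[f]:=f^{g-1}$ and put
$$\theta_\pm:=\tfrac12\Big((5+6y+5y^2)^2\pm(1+y)(11+10y+11y^2)\sqrt{5+6y+5y^2}\Big).$$

\begin{theorem}\label{so5}
For $d\in\{0,1\}$ we have
\begin{align*}
\frac{H_y(\cM^{d,\sst}(\SO_5))}{y^{10(g-1)}}={}&[\theta_+]+[\theta_-]+[(1-y)(1-y^2)(1-y^3)(1-y^4)]\\
&+\tfrac12[(1-y)^2(1-y^2)^2]+\tfrac{(-1)^d}2[(1-y^2)(1-y^4)]+B_d,
\end{align*}
where
\begin{align*}
B_0&=(2y-\tfrac32)[2(1-y^2)^2]+\tfrac{(y-1)^2}2[4(1+y)^2]+\tfrac{y^2-1}2[2(1+y^2)],\\
B_1&=(y-\tfrac32)[2(1-y^2)^2]-\tfrac{y-1}2[4(1+y)^2].
\end{align*}
\end{theorem}

Distinct geometric sequences are linearly independent and $\theta_\pm\notin\bC(y)$. So no formula of the shape \eqref{hausel}, a fixed combination of $(g-1)$-th powers of rational functions, exists for $\SO_5$.

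The article is organized as follows. Section \ref{sec:prelim} collects notation and the results we quote. As in \cite{GH}, the basic observation is that a Jacobian factor kills the $y$-genus. In Section \ref{sec:strata} we use this to compare different stratifications of unbounded stacks of Higgs bundles and chains. In Section \ref{sec:reduction} we pass from Higgs fields to endomorphisms by Serre duality, an idea taken from \cite{Ch,MS}. This reduces the singular stack to smooth ones, at the price of computing traces of diagram automorphisms.

For smooth stacks the $y$-genus is an index. The index formula of Teleman and Woodward \cite{TW} assumes that $\pi_1$ is free and does not include automorphisms. In Section \ref{sec:index} we prove the level zero case without these restrictions, by letting the point in their Hecke symmetry move along $C$.

Section \ref{sec:computation} combines this with Halpern-Leistner's localization theorem \cite{HL} and with the inversion method of Laumon and Rapoport \cite{LR}. Section \ref{sec:examples} treats $\PGL_2$ and $\SO_5$. Equations such as $b^\gamma=1$ are the Bethe equations of the physics literature \cite{NS,BFK}, and related residue formulas in ranks $2$ and $3$ appear in \cite{Tr}.

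\section{Preliminaries: $y$-genera, Higgs bundles and chains}\label{sec:prelim}

\subsection{The $y$-genus of a stack with an automorphism}
Let $\cX$ be a stack of finite type with affine stabilizers, acted on by a finite cyclic group $\langle\sigma\rangle$. We define $H_y(\cX,\sigma)$ like $H_y(\cX)$, with traces of $\sigma$ in place of dimensions.

This invariant is additive for constructible decompositions, and pieces moved by $\sigma$ do not contribute. It is preserved by morphisms that induce equivalences on $\bC$-points. An \emph{affine fibration} of rank $r$, by which we mean an iterated torsor under vector bundle stacks of total rank $r$, multiplies it by $y^r$. The $y$-genus of a quotient by a finite group is the average of the $H_y(\cX,\sigma)$.

\begin{lemma}\label{jac}
Let $Z$ be a torus with an action of $\sigma$, and $f\colon\cX\to\cY$ an equivariant torsor under $\Bun_Z^0$. Then, with determinants taken on $\Lie Z$,
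$$H_y(\cX,\sigma)=\frac{\det(1-\sigma)^g\det(1-y\sigma)^g}{\det(y-\sigma)}\,H_y(\cY,\sigma).$$
In particular $H_y(\cX,\sigma)=0$ if $(\Lie Z)^\sigma\neq0$.
\end{lemma}
\begin{proof}
The group stack $\Bun^0_Z=(\mathrm{Jac}(C)\otimes X_*(Z))\times BZ$ is connected. Hence $R^kf_!\bQ$ is canonically constant, with fibre $H^k_c(\Bun_Z^0)$. Now use the Leray spectral sequence.
\end{proof}

\subsection{Higgs bundles and chains}
Let $K$ be the canonical bundle, $o\in C$ a point, and $D$ a line bundle of degree $\ell$. We write $\cM_D^d(G)$ for the stack of pairs $(\cE,\phi)$ with $\cE\in\Bun_G^d$ and $\phi\in H^0(\fg_\cE\otimes D)$. Its substacks of semistable and of nilpotent pairs are $\cM_D^{d,\sst}(G)$ and $\cN_D^d(G)$. Thus $\cM^{d,\sst}(G)=\cM_K^{d,\sst}(G)$.

A rational cocharacter $\eta$ has a centralizer $G_\eta$. The stack of \emph{chains} $\cC^\delta_{\eta,D}$ classifies pairs with $\cE\in\Bun^\delta_{G_\eta}$ and $\phi\in H^0((\fg_{\eta=1})_\cE\otimes D)$. We often omit the index $\cE$ from associated bundles.

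We quote three results. The letter $\bL$ denotes the cotangent complex.

\begin{itemize}
\item[(A)] For reductive $G$, the stack $\cM_D^{d,\sst}(G)$ is a GIT quotient stack whose good moduli space is projective over the Hitchin base \cite[\S2.8]{Schm}. This persists when $D$ varies in a family, as one sees by locally embedding the family in a fixed line bundle.
\item[(B)] Let a reductive group $\Gamma$ act on a smooth quasi-projective variety $X$, with all points semistable and with projective quotient. Then $\cX=[X/\Gamma]$ satisfies $H^q(\cX,\Lambda^p\bL)=\gr_F^pH^{p+q}(\cX)$ \cite[\S7]{Te2}. Moreover, for connected reductive $M$, each connected component of a fibre of $\Bun_M\to\Bun_{M/[M,M]}$ has $R\Gamma(\cO)=\bC$ \cite{Te1,Te2}.
\item[(C)] (Virtual localization \cite[\S2.1]{HL}.) Let $\cY$ be a quasi-smooth derived stack with a $\Theta$-stratification with centres $\cZ_\beta$. Let $\bL^\pm$ be the parts of $\bL|_{\cZ_\beta}$ of positive and negative weight. Put $N=(\bL^+)^\vee$ and $\mathbb E_\beta=\Sym(\bL^-\oplus N)\otimes\det N[-\operatorname{rk}N]$. For a perfect complex $F$,
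$$\chi(\cY,F)=\chi(\cY^{\sst},F)+\sum\nolimits_\beta\chi(\cZ_\beta,F\otimes\mathbb E_\beta),$$
provided the cohomologies on the right are finite dimensional and almost all zero. This applies to the Harder--Narasimhan stratification of the derived stack of Higgs bundles \cite[\S1]{HL}.
\end{itemize}

\section{Stratifications of unbounded stacks}\label{sec:strata}

A \emph{filtration} of a $G$-bundle $\cE$ is a dominant real cocharacter $\lambda$ together with a reduction of $\cE$ to the parabolic subgroup $P_\lambda$. Using the Killing form, put
$$\deg\lambda:=\sum\nolimits_jj\deg\gr_j^\lambda\fg_\cE,\qquad f(\lambda):=\tfrac12|\lambda|^2-\deg\lambda.$$
The same formulas apply to filtrations of bundles under Levi subgroups.

Any two filtrations lie in a common apartment of the building of the generic fibre, and $\deg$ is concave on apartments \cite{Be}. The Harder--Narasimhan filtration $\mu$ of $\cE$ is the minimum of $f$. Hence
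\begin{equation}\label{convex}
f(\lambda)\geq f(\mu)+\tfrac12|\lambda-\mu|^2,\qquad f(\mu)=-\tfrac12|\mu|^2.
\end{equation}

A nilpotent section $\psi$ of $\fg\otimes D'$ extends at the generic point to an $\mathfrak{sl}_2$-triple $(\psi,h,\psi')$, and $h$ defines a filtration. The centralizer of $\psi$ lies in $\fg_{h\geq0}$. If $\psi$ is homogeneous for some commuting gradings, we can choose $h$ of degree $0$. We have
\begin{equation}\label{JM}
\deg h\geq-\tfrac12\deg(D')\,|h|^2,\qquad(\lambda,h)=\tfrac a2|h|^2\quad\text{if }[\lambda,\psi]=a\psi.
\end{equation}
The inequality holds because $(\operatorname{ad}\psi)^k\colon\gr^h_{-k}\to\gr^h_k\otimes D'^k$ is generically bijective. The equality follows from $(\lambda,[\psi,\psi'])=a(\psi,\psi')$.

Fix a rational number $s\geq0$. Let $(L,V)$ be either $(G,\fg)$ or $(G_\eta,\fg_{\eta=1})$. In the first case let $\cP=\cM^d_D(G)$ if $s=0$, and $\cP=\cN^d_D(G)$ if $s>0$. In the second case let $\cP$ be a stack of chains of fixed degree.

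Call a filtration $\lambda$ of the $L$-bundle \emph{admissible} if $\phi\in V_{\lambda\geq s}\otimes D$. It then has a graded pair, consisting of an $L_\lambda$-bundle of some degree $\delta$ and a section $\phi_s$ of $V_{\lambda=s}\otimes D$. Let $\cZ_\lambda^\delta$ be the stack of graded pairs such that
\begin{equation}\label{ss}
\deg\lambda'\leq(\lambda,\lambda')\quad\text{for all filtrations $\lambda'$ with }\phi_s\in V_{\lambda'\geq0}\otimes D.
\end{equation}
The next lemma is a variant of the constructions of Kempf and Harder--Narasimhan. Part (4) generalizes a vanishing theorem for chains used in \cite{GHS}.

\begin{lemma}\label{canonical}
\begin{enumerate}
\item The function $f$ has a unique minimum $\lambda$ on the admissible filtrations. It is rational, with bounded denominators.
\item An admissible $\lambda$ is this minimum if and only if its graded pair satisfies \eqref{ss}.
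\item We have $|\lambda-\mu|\leq c$, with $c$ independent of the pair.
\item On $\cZ^\delta_\lambda$ we have $\bH^2(\fl_{\lambda=j}\to V_{\lambda=j+s}\otimes D)=0$ if $j\geq0$ and $j+s+\ell>2g-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) One of $0$, $sh/2$, $s\eta$ is admissible, where $h$ belongs to $\phi$. Consider a Borel reduction of degree $\delta$. The admissible filtrations that it refines form one of finitely many rational polyhedra, and on it $f=\frac12|\lambda|^2-(\lambda,\delta)$. The degrees $\delta$ are bounded above in the dominance order, so for each polyhedron there are finitely many maximal ones. Thus the minimum is attained, at the projection of some $\delta$ to the affine span of a face. It is unique because, in an apartment, $f$ is strictly convex and admissibility is a convex condition.

(2) By convexity a local minimum is global. The filtrations near $\lambda$ are of the form $\lambda+\epsilon\lambda'$, with $\lambda'$ a filtration of the graded bundle. They are admissible exactly if $\phi_s\in V_{\lambda'\geq0}\otimes D$. The derivative of $f$ in this direction is $(\lambda,\lambda')-\deg\lambda'$.

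(3) For a chain, $\eta$ acts on the induced $G$-Higgs bundle by scaling $\phi$. By uniqueness, the two minima $\lambda,\mu$ for the induced pair are those for the chain. So assume $L=G$.

Fix $c_1\gg0$. Let $P=MU\supset P_\mu$ be the parabolic subgroup such that the simple roots of $M$ are those with $\alpha(\mu)\leq c_1$. Then $\phi\in\fp\otimes D$. Let $\mu_0$ be the projection of $\mu$ to the centre of $\fm$. All roots of $\fu$ exceed $c_1$ on $\mu_0$, and $|\mu-\mu_0|$ is bounded.

If $s>0$, let $h$ belong to the $\fm$-component of $\phi$; otherwise put $h=0$. Then $\mu_0+sh/2$ is admissible. By \eqref{JM} we have $f(\mu_0+sh/2)\leq-\frac12|\mu_0|^2+O(1)=f(\mu)+O(1)$. Now apply \eqref{convex}.

(4) By Serre duality, a nonzero $\bH^2$ gives a section $\psi\neq0$ of $\fg_{\lambda=-j-s}\otimes KD^{-1}$ commuting with $\phi_s$. In the chain case it has $\eta$-weight $-1$. It is nilpotent, since $j+s>0$ or $\deg KD^{-1}<0$. Its filtration $h$ is allowed in \eqref{ss}, so
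$$-\tfrac12(2g-2-\ell)|h|^2\leq\deg h\leq(\lambda,h)=-\tfrac12(j+s)|h|^2.$$
This contradicts the hypothesis.
\end{proof}

Let $\cP^\mu$ be the locus where the bundle has Harder--Narasimhan type $\mu$. Let $\cS_\lambda^\delta$ be the locus where the minimum has type $\lambda$ and degree $\delta$.

For fixed $\mu$, parts (1) and (3) leave finitely many $\lambda$. There are also finitely many $\delta$, because $\delta$ is bounded above and $(\lambda,\delta)$ is bounded below. The existence of an admissible filtration of given type and degree is a constructible condition. By induction on $f$, the $\cS_\lambda^\delta$ are therefore constructible, and they are bounded by (3).

From now on we assume
\begin{equation}\tag{$\star$}
s+\ell\geq2g-2.
\end{equation}
Lifting a graded pair to a filtered one proceeds in steps, governed by the complexes in (4) with $j>0$. So, on $\bC$-points, $\cS^\delta_\lambda$ is an affine fibration over $\cZ_\lambda^\delta$ of rank
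$$r(\lambda,\delta)=\chi(V_{\lambda>s}\otimes D)-\chi(\fl_{\lambda>0}).$$

\begin{proposition}\label{double}
Suppose that $(\star)$ holds and that $\sigma$ fixes $\eta$ and the degree of $\cP$. Then
$$H_y^\infty(\cP,\sigma):=\sum_\mu H_y(\cP^\mu,\sigma)=\sum_{\lambda,\delta}y^{r(\lambda,\delta)}H_y(\cZ_\lambda^\delta,\sigma).$$
Both sums run over $\sigma$-fixed types and have finitely many nonzero terms.
\end{proposition}
\begin{proof}
It suffices to show that $H_y(\cP^\mu\cap\cS^\delta_\lambda,\sigma)=0$ for $|\mu|\gg0$.

Define $P=MU\subset G$ as in the proof of (3), now with $c_1\gg c+s$. For large $|\mu|$ it is a proper $\sigma$-stable subgroup, so $\fz_M^\sigma\neq0$. We have $\phi\in\fp\otimes D$ and $H^1(\fu\otimes D)=0$. Hence passing to the Levi quotient $(\cE_{L\cap M},\phi_M)$ is an affine fibration on $\cP^\mu$.

By (3), $P_\lambda\subset P$ and $\fu\subset\fg_{\lambda>s}$. Thus $\lambda$ is an admissible filtration of the Levi quotient, with the same graded pair. By (2) it is the minimum for the Levi quotient, which therefore determines $(\lambda,\delta)$.

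Twisting the Levi quotient by a bundle of degree $0$ under the connected centre of $M$ changes neither $\mu$ nor $(\lambda,\delta)$. Lemma \ref{jac} gives the vanishing.
\end{proof}

\begin{corollary}\label{orbits}
\begin{enumerate}
\item If $\ell\geq2g-2$, then $H_y(\cM_D^{d,\sst}(G),\sigma)=H_y^\infty(\cM_D^d(G),\sigma)$.
\item If $s$ satisfies $(\star)$, then the substack $\cZ_{s\eta}^\delta\subset\cC^\delta_{\eta,D}$ satisfies $H_y(\cZ_{s\eta}^\delta,\sigma)=H_y^\infty(\cC^\delta_{\eta,D},\sigma)$.
\item For every $D$,
$$H_y^\infty(\cN_D^d(G),\sigma)=\sum_\eta\sum_{\delta\mapsto d}y^{\chi(\fg_{\eta>1}\otimes D)-\chi(\fg_{\eta>0})}H_y^\infty(\cC^\delta_{\eta,D},\sigma).$$
Here $2\eta$ runs over the dominant neutral elements of the $\sigma$-stable nilpotent orbits, $\delta$ is $\sigma$-fixed, and the sum is finite.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1) take $s=0$. Any $\lambda\neq0$ is central in $G_\lambda$ and acts trivially on $\fg_{\lambda=0}$, so Lemma \ref{jac} kills its term. For (2) apply the same argument to $\lambda-s\eta$.

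For (3) take $s>0$ satisfying $(\star)$ and write $\lambda=s\eta$. By (2) we get the formula with $\eta$ running over all dominant $\sigma$-fixed rational cocharacters.

Suppose the term $(\eta,\delta)$ is nonzero. By (2), $\cZ^\delta_{s\eta}$ is nonempty for all large $s$. Take a point of it, let $h$ belong to $\phi$, and put $\lambda'=h/2-\eta$. Then $\lambda'$ commutes with $\phi$, so $(\lambda',h)=0$ and $(\eta,\lambda')=-|\lambda'|^2$. From \eqref{JM} and \eqref{ss} we get
$$-\tfrac\ell4|h|^2-(\eta,\delta)\leq\deg\lambda'\leq-s|\lambda'|^2.$$
There are finitely many $G_\eta$-conjugacy classes of $h$. So for $s\gg0$ this forces $h=2\eta$.
\end{proof}

\section{Application: reduction to smooth stacks}\label{sec:reduction}

Put $n_k(G,\sigma,d):=H^\infty_y(\cN^d_{\cO(-2ko)}(G),\sigma)$ for $k\geq0$.

Stratify $\Bun_G$ by $h^0(\fg\otimes D)$. Over each stratum, $\cM_D$ and $\cM_{KD^{-1}}$ are vector bundles whose ranks differ by $\chi(\fg\otimes D)$. So Corollary \ref{orbits}(1) gives, for $\ell\geq2g-2$,
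\begin{equation}\label{serre}
H_y(\cM_D^{d,\sst}(G),\sigma)=y^{(\ell+1-g)\dim G}H_y^\infty(\cM^d_{KD^{-1}}(G),\sigma).
\end{equation}

\begin{proposition}\label{reduction}
\begin{enumerate}
\item The formula of Theorem \ref{main} holds with $n_0(\bar L,w,d)$ in place of $Z(\bar L,w,d)$.
\item There are series $a_j$, independent of $k$, with $n_k=\sum_{j=0}^{|\Phi^+|}a_jy^{-2jk}$ for all $k\geq0$.
\item For $k>0$ we have $n_k=y^{-(g-1+2k)\dim G}H_y(\cM^{d,\sst}_{K(2ko)}(G),\sigma)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Apply \eqref{serre} with $D=K$. The invariants of $\phi\in H^0(\fg_\cE)$ are constant, so its semisimple part is everywhere conjugate to one element of $\ft$. It reduces $\cE$ to the centralizer $L$ of this element. Hence $\cM_\cO(G)$ is decomposed into the stacks
$$[(\fz_L^{\rm reg}\times\cN_\cO(L))/W(L)],$$
where $\fz_L^{\rm reg}$ is the set of elements with centralizer $L$. M\"obius inversion gives $H_y(\fz_L^{\rm reg},w)=P_w(y)$.

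Each Harder--Narasimhan type for $G$ comes from finitely many types for $L$, so we can compute type by type. For $\nu\in\pi_1(L)^w$, the map from $\cN^\nu_\cO(L)$ to the corresponding stack for $\bar L$ is a torsor as in Lemma \ref{jac}. So only $w$ with $\fz_L^w=0$ contribute.

For these, $\det(y-w)=\det(1-yw)$, and $\pi_1(L)^w$ is torsion. The torsion subgroup $\pi_1([L,L])$ embeds in $\pi_1(G)$, so it is fixed by $w$. Thus exactly one $\nu$ lies over $d$ if $d\in\pi_1([L,L])$, and none otherwise. This gives the formula.

(2) Let $h=2\eta$ belong to a nilpotent orbit $O$. Twisting by the $G_\eta$-central bundle $h(\cO(ko))$ gives an isomorphism $\cC^\delta_{\eta,\cO}\cong\cC^{\delta+kh}_{\eta,\cO(-2ko)}$ that respects Harder--Narasimhan strata. It preserves $d$, because $h$ lies in the coroot lattice. It changes the exponent in Corollary \ref{orbits}(3) by
$$-k(\dim\fg_{\eta=1/2}+2\dim\fg_{\eta\geq1})=-k\dim O.$$
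Finally $\dim O$ is even and at most $2|\Phi^+|$.

(3) For $k>0$ every section of $\fg_\cE(-2ko)$ is nilpotent, so this is \eqref{serre}.
\end{proof}

The stacks in (3) are smooth, by Lemma \ref{canonical}(4) with $j=s=0$. By (2) their $y$-genera determine $n_0$.

\section{An index formula at level zero}\label{sec:index}

Fix $M=M_I$ and $\nu\in\pi_1(M)^\sigma$. A virtual representation $U$ of $M\rtimes\langle\sigma\rangle$ has a character $U(z)$ on $\exp(\ft^\sigma)\sigma$. It defines two classes on $\Bun_M^\nu$: the fibre $U_o$ at $o$, and $U_C:=R\Gamma(C,U\otimes K^{1/2})$.

Products of such classes have finite dimensional cohomology, because almost all Harder--Narasimhan strata have vanishing local cohomology \cite[\S1]{TW}. The same holds for the direct images used below. Let $\Ind$ denote the alternating trace of $\sigma$ on this cohomology. It is linear over the representation ring of $\langle\sigma\rangle$, so it depends only on the functions $U(z)$.

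Let $\cW$ be a virtual representation with coefficients in the maximal ideal of a ring of formal power series. For a $\sigma$-orbit $O$ of positive roots of $M$, define $e_O$ by $\det(1-z|\bigoplus_{\alpha\in O}\fm_\alpha)=1-e_O$. Thus $e_O=\pm\prod_{\alpha\in O}e^\alpha$. Put
$$\Delta_+:=\prod_O(1-e_O),\qquad\Delta:=\det(1-z\,|\,\fm/\ft),\qquad S:=\sum_O\frac{\log^2(-e_O)}{2|O|}-\cW(z).$$
In this section $Q$ and $Q_I$ are formed from the matrix $\partial_{\gamma_i}\partial_{\gamma_j}S/|j|$.

\begin{proposition}\label{index}
The equations $\exp(\partial_{\gamma_i}S)=1$ $(i\in I)$ have a formal solution $z_I\in u\exp(\ft_I)\sigma$ on which $\Delta$ is invertible. For any such solution
$$\Ind(e^{\cW_C}U_o)=m_I^{-2g}\,\CT_u\Big[U\,e^{\partial_{\bar\nu}\cW}\,\frac Q{Q_I}\Big(\frac Q\Delta\Big)^{g-1}\Big]_{z=z_I}.$$
\end{proposition}
\begin{proof}
\emph{Step 1: reduction.} Let $Z$ be the connected centre of $M$ and $Z_1=(1-\sigma)Z$. The functions $U(z)$ are spanned by characters of $\sigma$-stable irreducible representations of $M$, and these are trivial on $Z_1$. Pushing forward along the $\Bun^0_{Z_1}$-torsor to $\Bun_{M/Z_1}$ therefore only produces the factor $\det(1-\sigma|\Lie Z_1)^g=\prod_{i\notin I}|i|^g$.

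Replace $M$ by $M/Z_1$, so that $\sigma$ acts trivially on $Z$ and on $A:=M/[M,M]$. Choose the branch of $S$ for which $z_I$ is a critical point along $\ft_I$, and put $S_*(u):=S(z_I)$. The Hessian $S''_*$ is a Schur complement of $S''$. The vectors $\bar\gamma_i/|i|$ span a sublattice of index $m_I$ in $X_*(A)$. So it remains to prove, for the new $M$,
\begin{equation}\label{goal}
\Ind(e^{\cW_C}U_o)=\CT_u\big[U\,e^{-\partial_{\bar\nu}S_*}\det(S_*''|X_*(A))^g\,(Q_I/\Delta)^{g-1}\big].
\end{equation}

\emph{Step 2: Hecke symmetry over $C$.} Let $\bT$ be the torus whose characters are the $\sigma$-fixed weights of $M$. Consider the stack of triples consisting of a point of $C$, a bundle in $\Bun^\nu_M$, and a Borel reduction at the point. An element $f\in\bC[\bT][q^{\pm1}]$ defines a class on it, where $q$ stands for $K$.

Push $e^{\cW_C}f$ forward to $C\times\Bun_A^\nu=C\times J\times BA$, take the trace of $\sigma$, and apply the Chern character. This gives $\cI(f)\in H^{\rm ev}(C\times J)\otimes\bC[A]$, with formal coefficients. We may write $q=e^\epsilon$, where $\epsilon=c_1(K)$ and $\epsilon^2=0$. The map $\cI$ is $\bC[A]$-linear if a function $a(u)$ acts on the target by $a(ue^c)$. Here $c\in H^2(C\times J)\otimes\Lie A$ is the Chern class of the Poincar\'e bundle.

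Let $W$ be the Weyl group of $M$. The group $W^\sigma_{\rm aff}=W^\sigma\ltimes\bigoplus_{i\in I}\bZ\gamma_i$ acts on functions of $z$, with $\gamma$ acting by $z\mapsto q^\gamma z$. Consider the formal expression
$$\Psi=\exp\Big(\frac{q^{1/2}}{1-q}\cW\Big)\prod_O\prod_{k\geq0}(1-q^{k|O|}e_O)^{-1}(1-q^{(k+1)|O|}e_O^{-1})^{-1}.$$
The ratios $w\Psi/\Psi$ are regular, so $w*f:=w(f\Psi)/\Psi$ is an action. We claim that $\cI(w*f)=\cI(f)$.

It suffices to treat the generator $w$ attached to a $\sigma$-orbit of simple affine roots. This orbit defines a parahoric subgroup. Our stack is a flag bundle over the corresponding stack of parahoric bundles, and the latter still maps to $C\times\Bun_A$. Let $\Delta_w$ be the product of those factors $1-q^me_O^{\pm1}$ that belong to the parahoric Levi factor. By the Atiyah--Bott fixed point formula, the direct image of $f$ has character $f/\Delta_w+w(f/\Delta_w)$.

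Let $\varpi$ be a local coordinate. For a representation $U$, let $U'\subset U[[\varpi]]$ be the largest lattice stable under the parahoric subgroup. Then $U_C$ is the sum of a class pulled back from the parahoric stack and the class $q^{1/2}(U/(1-q)-\operatorname{ch}U')$. The character $\operatorname{ch}U'$ is $w$-invariant, and so is the product of the factors not in $\Delta_w$. The projection formula now gives the claim.

\emph{Step 3: the solutions.} First let $\cW=0$ and $q=1$. By Borel--Weil--Bott, every monomial is congruent, in the coinvariants of $*$, to $0$ or to $\pm$ a monomial that is antidominant for the affine root system. At level zero these are the characters of $A$. So $1$ generates the coinvariants over $\bC[A]$. It does so freely, because $\cI(1)=1$ by (B).

A translation $\gamma$ acts by multiplication with $\exp(\partial_\gamma S)$. So the coinvariants are supported on the locus of solutions, which is finite \'etale over $A$. A solution with $\Delta=0$ is fixed by a reflection whose multiplier there is $-1$, since $\Delta_+$ has simple zeros. It contributes nothing.

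A solution $z$ with $\Delta\neq0$ gives the $*$-invariant functional $f\mapsto\sum_{w\in W^\sigma}w(f/\Delta_+)(z)$. On $W^\sigma$-invariant functions this is evaluation at $z$. As the coinvariants have rank one, these solutions form exactly one $W^\sigma$-orbit over each point of $A$.

On this orbit $\Delta=Q_I$. To check this we may assume that $M$ is simply connected and semisimple. Then $(\bT,W^\sigma,\Delta_+)$ are the torus, Weyl group and Weyl denominator of a simply connected group \cite{Ja}, so the orbit is free. All solutions together form a coset of a finite group of order $Q_I$. The $|W^\sigma|$ monomials $\pm e^{\rho-w\rho}$ of $\Delta_+$ restrict to distinct characters of this group, because $\rho$ lies in the interior of the alcove for the form $\sum_{\alpha>0}\alpha\otimes\alpha$. Parseval's identity gives $|W^\sigma|\Delta=|W^\sigma|Q_I$.

For general $\cW$ all solutions deform uniquely. After the base change $Z\to A$ they form a disjoint union of sheets.

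\emph{Step 4: the functional.} Modulo $\epsilon^2$ one computes
$$\gamma*f=f(q^\gamma z)\exp\big(\partial_\gamma S+\tfrac\epsilon2\partial^2_\gamma S-\epsilon\rho(\gamma)\big).$$
Hence the span of the elements $\gamma*f-f$ contains the cube of the ideal of the solutions, and we can complete along each sheet.

Near a sheet choose the branch of $S$ with $\partial_\gamma S=0$ on it. Then $\gamma$ acts as $\exp\nabla_\gamma$, where $\nabla_\gamma=\epsilon\partial_\gamma+\partial_\gamma S-\epsilon\rho(\gamma)$ is topologically nilpotent. So the coinvariants of the translations are the quotient by the images of the $\nabla_\gamma$. This quotient has rank one. The class of $f$ in it is proportional to the formal Laplace expansion of $\int_{\ft_I}fe^{-\rho}e^{S/\epsilon}$ at the critical point.

As in Step 3, the sheets with $\Delta=0$ drop out and the others are permuted transitively. Let $U$ be $W^\sigma$-invariant. Since $\sum_w1/w\Delta_+=1$, the class of $U$ is a constant multiple of the class of $U\Delta_+$ on the single sheet $z_I$. Also $e^{-\rho}\Delta_+$ is a constant multiple of $\Delta^{1/2}$. Therefore
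\begin{equation}\label{laplace}
\cI(U)=\frac{\int U\Delta^{1/2}e^{S/\epsilon}}{\int\Delta^{1/2}e^{S/\epsilon}}\cdot\cI(1),
\end{equation}
and the denominator is proportional to $e^{S_*/\epsilon}(\Delta/Q_I)^{1/2}(1+O(\epsilon))$.

\emph{Step 5: integration.} The class $\cI(1)$ is pulled back from $J$. Replace $\cW$ by $a\cW$. Riemann--Roch on $C$ and \eqref{laplace} give
$$\partial_a\cI(1)=\int_C\cI(\cW)=-\cI(1)\,\partial_a\int_C\Big(S_*+\frac\epsilon2\log\frac\Delta{Q_I}\Big)(ue^c).$$
We have $\int_C\epsilon=2g-2$ and $\int_CS_*(ue^c)=\partial_{\bar\nu}S_*-\vartheta$. Here $\vartheta\in H^2(J)$ is the theta class of the form $S_*''$, so that $\int_Je^\vartheta=\det(S_*''|X_*(A))^g$.

At $a=0$ we have $\cI(1)=1$ and $\Delta=Q_I$, and $S_*$ is constant. Hence
$$\cI(1)=(Q_I/\Delta)^{g-1}\exp(\vartheta-\partial_{\bar\nu}S_*).$$
Restricting \eqref{laplace} to $o\in C$ multiplies this by $U(z_I)$. Integrating over $J$ and taking $A$-invariants proves \eqref{goal}.
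\end{proof}

\section{Computation of the $y$-genus}\label{sec:computation}

\begin{proposition}\label{twisted}
Let $\ell=2g-2+p$ with $p>0$, and let $d\in\pi_1(G)^\sigma$. Then
$$H_y(\cM_D^{d,\sst}(G),\sigma)=y^{\ell\dim G}\,\CT_t\langle R^p\rangle_d\big|_{v=1/y}.$$
\end{proposition}
\begin{proof}
The right side is the same for $\sigma$ and $\sigma^{-1}$, so we need not distinguish traces on a space from traces on its dual. Write $\cM=\cM_D^{d,\sst}(G)$. Let $\bG_m$ scale $\phi$, with character $t$ on linear functions. Let $\chi$ denote the $t$-graded alternating trace of $\sigma$ on coherent cohomology, and put $\Lambda_{-v}=\sum(-v)^n\Lambda^n$.

\emph{Step 1: Hodge theory.} Consider
$$\overline\cM=\big[\big(\cM\times\mathbb A^1-\{\phi\text{ nilpotent}\}\times\{0\}\big)/\bG_m\big].$$
It is smooth and contains $\cM$ as the complement of a smooth divisor $\cD$. By (A), statement (B) applies to $\overline\cM$ and $\cD$. The scaling action extends to $\overline\cM$. It fixes $\cD$ and has nonzero weight on its normal bundle.

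Filter by the order of the pole along $\cD$. In weight $0$ only the first order pole of $\Lambda^{n-1}\bL_\cD\otimes\cO_\cD(-\cD)\subset\Lambda^n\bL|_\cD$ contributes. Thus
$$\CT_t\chi(\cM,\Lambda_{-v}\bL)=\chi(\overline\cM,\Lambda_{-v}\bL)-v\,\chi(\cD,\Lambda_{-v}\bL).$$
By (B) and the Gysin sequence this equals $\sum(-1)^k\operatorname{tr}(\sigma|\gr^n_FH^k(\cM))v^n$. Since $\dim\cM=\ell\dim G$, Poincar\'e duality reduces us to proving
\begin{equation}\label{equivariant}
\chi(\cM,\Lambda_{-v}\bL)=\langle R^p\rangle_d.
\end{equation}

\emph{Step 2: localization.} Put $D'=KD^{-1}$. The derived stack of all Higgs bundles has
$$\bL=R\Gamma(\fg K)-tR\Gamma(\fg D'),$$
and its structure sheaf pushes forward to $\Lambda_{-t}R\Gamma(\fg D')$ on $\Bun_G$.

The $\sigma$-stable Harder--Narasimhan strata have centres $\cM_D^{\nu,\sst}(M_I)$. Here $\nu\mapsto d$ is $\sigma$-fixed, and $\alpha(\bar\nu)>0$ for the simple roots $\alpha$ outside $M_I$. Write $\fg=\fu^-\oplus\fm_I\oplus\fu$, and let $2\rho_I$ be the sum of the roots in $\fu$. Then $N=t^{-1}R\Gamma(\fu^-D)-R\Gamma(\fu^-)$, and the class $\mathbb E$ of (C) is
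$$\mathbb E_I=\frac{\Lambda_{-t}R\Gamma(\fu^-D')\;\Lambda_{-1}R\Gamma(\fu^-)}{\Lambda_{-1}R\Gamma(\fu^-K)\;\Lambda_{-1/t}R\Gamma(\fu^-D)}\,\det(-z|\fu^-)_o^{\ell}\;t^{2\rho_I(\nu)-(g-1+p)\dim\fu}.$$
We have moved all evaluation points to $o$, which does not affect indices.

For any $\nu$, let $\chi_I(\nu)$ and $\chi_I^{\sst}(\nu)$ be the values of $\chi(\Lambda_{-v}\bL\otimes\mathbb E_I)$ on $\cM_D^\nu(M_I)$ and on its semistable part.

Fix a power of $v$. The part of the class of central weight $0$ is $t^{2\rho_I(\nu)}$ times a finite expression in tautological complexes, and this expression does not depend on $\nu$. The semistable stacks fall into finitely many classes under twisting by central bundles. Such twists change tautological complexes only by fibres at $o$. So by (A), the cohomology computing $\chi_I^{\sst}(\nu)$ has finite dimensional weight spaces, in weights $\geq2\rho_I(\nu)-O(1)$.

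Hence (C) applies weight by weight, equivariantly for $\sigma$, to each $M_I$. It gives
$$\chi_I(\nu)=\sum_{I'\subset I}\ \sum_{\nu'\mapsto\nu}\tau_{I'}^I(\nu')\,\chi^{\sst}_{I'}(\nu').$$
Here $\tau^I_{I'}$ is the indicator function of the conditions $\alpha(\bar\nu')>0$ for $\alpha\in i\in I-I'$.

Let $\hat\tau_I$ be the indicator function of $\bar\nu\in\sum_{i\notin I}\mathbb R_{>0}\bar\gamma_i$. Langlands' lemma \cite{LR} says that $\sum_{I\supset I'}(-1)^{|\Sigma-I|}\tau_{I'}^I\hat\tau_I=0$ for $I'\neq\Sigma$. Therefore
\begin{equation}\label{inversion}
\chi(\cM,\Lambda_{-v}\bL)=\sum_I(-1)^{|\Sigma-I|}\sum_{\nu\mapsto d}\hat\tau_I(\nu)\chi_I(\nu).
\end{equation}
All sums converge $t$-adically, because $\tau^I_{I'}\hat\tau_I\leq\hat\tau_{I'}$ and $\rho_{I'}$ is proper on the support of $\hat\tau_{I'}$. The degrees $\nu$ in \eqref{inversion} correspond bijectively to the vectors $\bar\nu=\sum_{i\notin I}k_i\bar\gamma_i$ with $k_i\in d_i+\bZ_{\geq0}$.

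\emph{Step 3: evaluation.} The Adams--Riemann--Roch theorem \cite{Ko} gives $\psi^k(U_C)=\frac1k(\psi^kU)_C$. Thus under $\Ind$, for a line bundle $F$ on $C$,
$$\Lambda_{-a}R\Gamma(U\otimes F)=\exp\Big(-\sum_k\frac{a^k}{k^2}(\psi^kU)_C\Big)\det(1-az|U)_o^{\deg F+1-g}.$$
Apply this to
$$\chi_I(\nu)=\Ind\big(\Lambda_{-v}\bL\otimes\Lambda_{-t}R\Gamma(\fm_ID')\otimes\mathbb E_I\big).$$
The parameters of the factors involving $\fu^-$ may be treated as formal, since only finitely many terms have a given central weight. The class takes the form $t^{2\rho_I(\nu)}e^{\cW_C}U_o$.

The $\gamma$-derivative of $-\sum a^k\psi^kU/k^2$ is $\sum_jj\log\det(1-az|U_{\gamma=j})$. We also have $\det(1-az|\fu)\det(-z|\fu^-)=a^{\dim\fu}\det(1-z/a|\fu^-)$. Collecting factors gives
$$t^{2\rho_I(\gamma)}e^{-\partial_\gamma S}=b^\gamma,\qquad U=\Big(\frac{\det(1-vz|\fg)}{\det(1-z|\fg/\fm_I)}\Big)^{g-1}R^{g-1+p}.$$
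So $z_I$, $Q$ and $Q_I$ of Section \ref{sec:index} are those of the introduction. Proposition \ref{index} yields
$$\chi_I(\nu)=m_I^{-2g}\,\CT_x\Big[R^p\,\Theta^{g-1}\frac Q{Q_I}\,b^{\bar\nu}\Big]_{z=z_I}.$$
Summing the geometric series in \eqref{inversion} proves \eqref{equivariant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $v=1/y$. By Propositions \ref{reduction}(3) and \ref{twisted}, we have $n_k=y^{(g-1)\dim G}\CT_t\langle R^{2k}\rangle_d$ for $k>0$. The polynomial
$$\sum_kc_kX^k:=1-\prod_{j=0}^{|\Phi^+|}(1-v^{-2j}X)$$
has no constant term, and takes the value $1$ at $X=v^{2j}$ for $0\leq j\leq|\Phi^+|$. By Proposition \ref{reduction}(2),
$$n_0(G,\sigma,d)=\sum_{k>0}c_kn_k=Z(G,\sigma,d).$$
This holds for all $(G,\sigma,d)$, so Proposition \ref{reduction}(1) finishes the proof.
\end{proof}

\section{The groups $\PGL_2$ and $\SO_5$}\label{sec:examples}

\subsection{Rank one}
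For $\PGL_2$ put $x=\alpha(z)^{-1}$. Then $b^{\alpha^\vee}=\beta^2$, where
$$\beta=\frac{(x-v)(t-x)(1-tvx)}{(x-tv)(1-tx)(1-vx)}.$$
For $I=\Sigma$ the solution is $x=-1$. There $\Theta=(1-v)(1-v^2)$ and $R=1$ at $t=0$.

For $I=\emptyset$ we have $m_I=2$. If $p>0$, the only pole inside the circle of integration is the small root $x_*$ of $\beta=-1$. It satisfies
$$x_*+x_*^{-1}+2=\frac{(1+t)(1+v)(1+tv)}{2tv},\qquad R=-v\,\frac{1+tv}{1+t},\qquad\frac\Theta4=-2v(1+v)R.$$
Taking the residue gives
\begin{equation}\label{pgl2}
Z(\PGL_2,1,d)=[(1-y)(1-y^2)]+\tfrac{(-1)^d}2[2(1+y)].
\end{equation}
For $d=1$ this is \eqref{hausel} with $n=2$.

\subsection{Proof of Theorem \ref{so5}}
We use Proposition \ref{reduction}(1), and compute $n_0(\SO_5,1,d)$ orbit by orbit from Corollary \ref{orbits}(3). Recall that $\sum_kH_y(\Sym^kC)\xi^k=[(1-\xi)(1-y\xi)]$. By \cite{AB}, $H_y(\Bun_G^d)=[\prod(1-y^{e})(1-y^{e+1})]$, where $e$ runs over the exponents of $G$.

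\emph{Proper Levi subgroups.} The subgroup $\bG_m\times\SO_3$ contributes $(y-1)[2(1+y)]$ times \eqref{pgl2}. For $d=0$, the subgroup $\GL_2$ contributes the same, and $T$ contributes
$$\tfrac12(y-1)(y-3)[4(1+y)^2]+\tfrac12(y^2-1)[2(1+y^2)],$$
from $w=-1$ and from the two Coxeter elements. For $d=1$ these two subgroups do not occur.

\emph{The zero, regular and minimal orbits.} The zero orbit gives $H_y(\Bun^d_{\SO_5})$. The regular orbit gives
$$\sum_{k_1\equiv d,\ k_2}y^{2g-2-k_1-k_2}H_y(\Sym^{k_1}C\times\Sym^{k_2}C),$$
and the sum over $k_2$ vanishes. For the minimal orbit, a chain is a rank $2$ bundle of degree $k\equiv d$ with a section of its determinant. This gives
\begin{multline*}
\sum_{k\equiv d}y^{3g-3-2k}H_y(\Sym^kC)\,[(1-y)(1-y^2)]\\
=\tfrac12[(1-y)^2(1-y^2)^2]+\tfrac{(-1)^d}2[(1-y^2)(1-y^4)].
\end{multline*}

\emph{The subregular orbit.} Here $G_\eta=\bG_m\times\PGL_2$. A chain consists of a line bundle $F$ of degree $k$ and an $F$-valued $\PGL_2$-Higgs bundle of degree $e\in\{0,1\}$, with $k+e\equiv d$. The exponent in Corollary \ref{orbits}(3) is $3(g-1-k)$.

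Let $\cQ=\cZ^\delta_{s\eta}$ for $s\gg0$. On $\cQ$ we have $h=2\eta$, which means that the $\PGL_2$-Higgs field is not nilpotent. A reduction not preserved by the Higgs field has degree bounded in terms of $k$, so it imposes no condition for large $s$. Thus $\cQ$ is the non-nilpotent locus in the derived stack $\cQ'$ of chains whose $\PGL_2$-Higgs bundle is semistable.

The stack $\cQ$ is smooth of dimension $3k+g-1$, and (B) applies to it. Hence the orbit contributes $y^{4(g-1)}\sum_{k+e\equiv d}\chi_{k,e}$, where $\chi_{k,e}=\chi(\cQ,\Lambda_{-v}\bL)$ and $v=1/y$.

Put $\mathsf F(t)=\sum_m\chi(\cQ',\Lambda_{-v}\bL\otimes F_o^m)t^m$. The Hitchin map sends $\cQ'$ to the stack of pairs $(F,a\in H^0(F^2))$, with coherent direct images by (A), and $\cQ$ is the preimage of $a\neq0$. So each $v$-coefficient of $\mathsf F$ is a Hilbert series, and $\chi_{k,e}$ is the value at $m=0$ of the Hilbert quasi-polynomial. That is,
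$$\chi_{k,e}=-\sum_{t=\pm1}\Res\mathsf F(t)\,\frac{dt}t.$$

We compute $\mathsf F$ by Steps 2 and 3 of Proposition \ref{twisted}, where $t$ is now the character of $F^{-1}$. On $\Bun_{G_\eta}$ we use Proposition \ref{index}, and on $\Bun_T$ ordinary Riemann--Roch. With $\beta$ and $R$ as for $\PGL_2$, put
$$\mathsf J=\frac{\partial(\log\beta,\log R)}{\partial(\log x,\log t)},\qquad\Xi=\frac{(1-v)\,\mathsf J\,\det(1-vz|\mathfrak{sl}_2)}{R\,(2-x-x^{-1})}.$$
The result is
$$\mathsf F=\Big((4\Xi)^{g-1}R^k\,t\partial_t\log R\Big)\Big|_{x=-1}-\CT_x\Big[\Xi^{g-1}R^k\,\mathsf J\,\frac{\beta^{2-e}}{1-\beta^2}\Big].$$

In the second term the integrand, multiplied by $dx/x$, is regular at $x=0$ and $x=v$. This leaves the residues at $x=tv$ and $x=x_*$.

The residue at $x=tv$ has no pole near $t=\pm1$ for small $v$. Indeed, the only collision of poles there is at $(x,t)=(v,1)$. Blow up this point. Along the exceptional curve, $\beta$ and $R$ are nonconstant units, $\mathsf J$ has at most a simple pole, and $\det(1-vz)$ vanishes. So the form
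$$\Xi^{g-1}R^k\frac{\beta^{2-e}}{1-\beta^2}\,d\log\beta\wedge d\log R$$
is regular along it. This residue therefore does not contribute to $\chi_{k,e}$.

Let $(R_1,\Xi_1)$ be the value of $(R,4\Xi)$ at $x=-1$, and $(R_2,\Xi_2)$ the value of $(R,\Xi)$ at $x_*$. Explicitly,
\begin{align*}
R_1&=\frac{(1-tv)(1+tv)^2}{(1-t)(1+t)^2},&\Xi_1&=-(1-v)^4(1+v)\frac{t(1-t)(1-3(1+v)t+vt^2)}{(1-tv)(1+tv)^4},\\
R_2&=-v\,\frac{1+tv}{1+t},&\Xi_2&=-2(1-v)^2(1+v)\frac t{(1+tv)^2}.
\end{align*}
We have shown that
\begin{equation}\label{sub}
\chi_{k,e}=-\sum_{t=\pm1}\Res\Big(\Xi_1^{g-1}R_1^k\,d\log R_1+\tfrac{(-1)^e}2\,\Xi_2^{g-1}R_2^k\,d\log R_2\Big).
\end{equation}
All poles of $R_i$ lie at $t=\pm1$, and $\Xi_i$ has poles only at zeros of $R_i$. So the trace of $\Xi_i^{g-1}$ along $R_i\colon\mathbb P^1\to\mathbb P^1$ is a polynomial in $R_i^{-1}$, and \eqref{sub} extracts its $k$-th coefficient. Therefore
$$\sum_{k+e\equiv d}\chi_{k,e}=\sum_{R_1(t)=1}\Xi_1(t)^{g-1}+\tfrac{(-1)^d}2\,\Xi_2^{g-1}\big|_{R_2=-1}.$$

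The equation $R_2=-1$ gives $t=-1/(1+v)$ and $y^4\Xi_2=2(1-y^2)^2$. The equation $R_1=1$ has the root $t=0$, where $\Xi_1=0$. Its other two roots are $t^{-1}=\frac12(1+v+\kappa)$ with $\kappa^2=5+6v+5v^2$. There
$$\Xi_1=\tfrac12\kappa(1+v+\kappa)(2+2v-\kappa)^2,$$
so that $y^4\Xi_1=\theta_\pm$. The subregular orbit thus contributes
$$[\theta_+]+[\theta_-]+\tfrac{(-1)^d}2[2(1-y^2)^2].$$
Adding all contributions proves Theorem \ref{so5}.\qed

\begin{remark}
For $k=0$, formula \eqref{sub} reads $\chi_{0,e}=(2^{2g-1}+\frac{(-1)^e}2)(2+2v)^{g-1}$. This can be checked directly, because $\cQ$ is then a stack of semistable $\mathrm O_2$-bundles. For each $e$ it has $2^{2g}-1$ components that are Prym varieties modulo $\pm1$, each giving $\frac12(2+2v)^{g-1}$. For $e=0$ there is also $[\Bun^0_{\bG_m}/\pm1]$, which gives $(2+2v)^{g-1}$.
\end{remark}

\begin{remark}
Like the theorem of \cite{GH}, our results concern the stack. When strictly semistable objects exist, the $y$-genus of the coarse moduli space is a different invariant, which we do not compute. Formula \eqref{hausel} and Theorem \ref{so5} suggest that $Z(G,\sigma,d)$ is always a finite combination of $(g-1)$-th powers of algebraic functions of $y$. We have not proved this in general.
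\end{remark}

\end{document}
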